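\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Bis}{\mathrm{Bis}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{es}[thm]{Example}

\title{Conformal obstructions in Hermitian and hypercomplex Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the Chern-Yamabe conjecture of Angella, Calamai and Spotti in every complex dimension at least two. Counterexamples exist on projective manifolds, among balanced metrics, and among hyperhermitian metrics. We also show that the Bismut-Yamabe problem may have no solution, even on tori and for hyperhermitian metrics. The main tool is an energy estimate, valid in all real dimensions at least three, for Liouville equations of small total mass. Finally, we find the exact threshold for solvability in a family of Vaisman classes on Hopf surfaces.
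\end{abstract}

\maketitle

\section{Introduction}

Once the K\"ahler condition is dropped, a compact complex manifold has no preferred Hermitian metric. One of the most basic attempts at selecting one is to make a scalar curvature constant within a conformal class. Angella, Calamai and Spotti \cite{ACS} proposed the following.

\smallskip
\noindent\textbf{Chern-Yamabe conjecture.} \emph{Every conformal class of Hermitian metrics on a compact complex manifold contains a metric of constant Chern scalar curvature.}
\smallskip

Recall that the \emph{Gauduchon degree} of a conformal class is the total Chern scalar curvature of its Gauduchon metric of unit volume. The conjecture is proved in \cite{ACS} when the degree is non-positive. In particular, it holds for all classes on manifolds with pseudoeffective canonical bundle. In positive degree one faces a Liouville equation of the unfavourable sign, which is supercritical as soon as the real dimension exceeds two. Here existence is known under additional hypotheses, such as smallness of the curvature, and to our knowledge no class without solutions was known. See \cite{ACS,CZ}, and \cite{Fusi,Yu} for the prescribed curvature problem. The analogous \emph{Bismut-Yamabe problem} was posed by Barbaro \cite{Bar}, who solved it in complex dimension at least three when the corresponding degree is non-negative.

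Both problems are natural in Hypercomplex Geometry. Fusi and Gentili \cite{FG} showed that the Chern and Bismut scalar curvatures of a hyperhermitian metric are the same for all the complex structures involved. They related the search for quaternionic Gauduchon metrics to the prescription of the Bismut scalar curvature. They also introduced HKT-Einstein metrics, which have constant Chern scalar curvature. In real dimension four the problem of finding such metrics with constant Einstein factor is precisely the Chern-Yamabe problem, see Brienza and Streets \cite{BS}.

Our first theorem disproves the conjecture on a large class of manifolds.

\begin{thm}\label{Thm:A}
Let $Y$ be a compact complex manifold of dimension $k\geq 2$ such that neither $K_Y$ nor $K_Y^{-1}$ is pseudoeffective. Let $Z$ be a compact Ricci-flat K\"ahler manifold of dimension $l\geq 2$, and assume $k+l\geq 5$. Then $Y\times Z$ carries a conformal class containing no metric of constant Chern scalar curvature.

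If $Y=\mathbb{P}^1\times\Sigma$, where $\Sigma$ is a curve of genus at least two, the class can be chosen to contain a balanced metric.
\end{thm}

\noindent Taking for $Z$ an abelian variety, we get projective counterexamples in every dimension at least five. Note that the balanced case is the one in which the problem is variational.

The same method applies to the Bismut connection.

\begin{thm}\label{Thm:B}
Let $X_1,X_2,X_3$ be compact Ricci-flat K\"ahler manifolds of positive dimension. Then $X_1\times X_2\times X_3$ carries a conformal class containing no metric of constant Bismut scalar curvature. If the three factors are hyperk\"ahler, the class can be chosen to be hyperhermitian.
\end{thm}

In quaternionic dimension one every compact hyperhermitian manifold is conformal to one of constant Chern scalar curvature, by Boyer's classification (see \cite[Section 6.1]{FG}). This does not persist in higher dimensions.

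\begin{thm}\label{Thm:C}
For every sufficiently large $n$ there is a compact hyperhermitian manifold of quaternionic dimension $n$ whose conformal class contains no metric of constant Chern scalar curvature.
\end{thm}

Our last theorem covers all complex dimensions $m\geq 2$ and is sharp. Given $a_1\geq a_2>0$, let $\xi$ be the vector field on $\C^2\setminus\{0\}$ whose flow is $(z_1,z_2)\mapsto(\mathrm{e}^{a_1t/2}z_1,\mathrm{e}^{a_2t/2}z_2)$. Let $\mathbb{T}^2$ act by rotating the coordinates. Let $(T,\omega_T)$ be a flat complex torus of dimension $m-2$, acting on itself by translations. Choose $\tau\in\mathbb{T}^2\times T$ generating a dense subgroup and set
\begin{equation}\label{eq:Hopf}
X=\bigl((\C^2\setminus\{0\})\times T\bigr)/\langle\tau\circ\exp\xi\rangle\,.
\end{equation}
For $m=2$ this is a diagonal Hopf surface. We call a smooth $\mathbb{T}^2$-invariant function $\psi$ on $\C^2\setminus\{0\}$ \emph{admissible} if $\xi\psi=1$ and $\omega_\psi:=\mathrm{e}^{-\psi}\sqrt{-1}\partial\bar\partial\mathrm{e}^{\psi}$ is positive. Then $\omega_\psi$ is a Vaisman metric and $\omega_\psi+\omega_T$ descends to $X$.

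\begin{thm}\label{Thm:D}
For all $a_1\geq a_2>0$ there are admissible functions $\psi$ such that $\omega_\psi$ has positive Chern scalar curvature. For any such $\psi$, the conformal class of $\omega_\psi+\omega_T$ on $X$ contains a metric of constant Chern scalar curvature if and only if
\[
a_1<(2m-1)a_2\,.
\]
\end{thm}

\noindent In particular, the conjecture already fails on Hopf surfaces with $a_1\geq 3a_2$. We stress that our results concern conformal classes. They do not decide the existence question for HKT-Einstein metrics raised in \cite{FG}, nor the quaternionic Calabi conjecture of Alesker and Verbitsky \cite{AV}.

\smallskip
Let us describe the proofs and the earlier ideas on which they rest. Warping the factor $Z$ turns both problems into a Liouville equation with a weight $w$ that we are free to choose, and whose total mass can be made small. We let $w$ have a tall and narrow peak. A solution would like to put its mass on the peak, but the peak has too little capacity to carry it. The difficulty is to exclude solutions that concentrate elsewhere, since in the supercritical range there is no compactness.

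We overcome this with an energy estimate, Proposition \ref{Prop:energy}, which plays the role of the small mass estimate of Brezis and Merle \cite{BM} in dimension two. It combines Pohozaev's identity \cite{Poh} with a covering argument and with a monotonicity formula of the type introduced by Pacard \cite{Pac}. Such formulae have been used for the exponential nonlinearity in the partial regularity theory of Da Lio \cite{DL} and Wang \cite{Wang}. Here we assume neither stability nor a bound on the energy.

Theorems \ref{Thm:C} and \ref{Thm:D} use in addition that a Killing component of the Lee field forces every solution to be symmetric. This is a version of the dissipation identity for Emden-Fowler equations on cylinders, cf.\ \cite{BVV}. The equation obtained in Theorem \ref{Thm:D} is a mean field equation on a sphere with two cone points. Our existence argument for it is the subcritical one of Troyanov \cite{Tro}, while the obstruction is of Kazdan-Warner type \cite{KW}, cf.\ also \cite{BLT}.

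\smallskip
The paper is organised as follows. Section \ref{Sec:pre} contains the reduction to a Liouville equation and the symmetry lemma. In Section \ref{Sec:Liou} we prove the energy estimate and deduce a non-existence theorem. Theorems \ref{Thm:A} and \ref{Thm:B} are proved in Section \ref{Sec:AB}, Theorem \ref{Thm:C} in Section \ref{Sec:C}, and Theorem \ref{Thm:D} in Section \ref{Sec:D}.

\section{Preliminary results}\label{Sec:pre}

All manifolds are connected, and $\Delta=\dv\nabla$ denotes the Riemannian Laplacian.

\subsection{Scalar curvatures}
Let $(X,I,g)$ be a Hermitian manifold of complex dimension $m\geq 2$ and let $\omega=g(I\cdot,\cdot)$. The Lee form $\theta$ is defined by $d\omega^{m-1}=\theta\wedge\omega^{m-1}$. The metric is \emph{balanced} if $\theta=0$ and \emph{Gauduchon} if $d^*\theta=0$. On a compact manifold every conformal class contains a unique Gauduchon metric of unit volume \cite{Gau}.

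We shall use the following standard formulae, see \cite{Gau2,ACS,Bar}:
\begin{gather}
\Delta^{\Ch}f:=\tr_\omega(\sqrt{-1}\partial\bar\partial f)=\tfrac12\bigl(\Delta f-\theta^\sharp f\bigr)\,,\qquad s^{\Ch}=-\Delta^{\Ch}\log\det(g_{j\bar k})\,,\label{eq:lap}\\
s^{\Bis}=s^{\Ch}+\tr_\omega\sqrt{-1}\bigl(\partial\theta^{0,1}-\bar\partial\theta^{1,0}\bigr)=s^{\Ch}-d^*\theta-|\theta|^2\,.\label{eq:bis}
\end{gather}
The Lee form of $\mathrm{e}^f\omega$ is $\theta+(m-1)df$, and hence
\begin{equation}\label{eq:conf}
\mathrm{e}^fs^{\Ch}(\mathrm{e}^f\omega)=s^{\Ch}(\omega)-m\Delta^{\Ch}f\,,\qquad
\mathrm{e}^fs^{\Bis}(\mathrm{e}^f\omega)=s^{\Bis}(\omega)+(m-2)\Delta^{\Ch}f\,.
\end{equation}
If $X$ is compact and $\omega$ is Gauduchon, the image of $\Delta^{\Ch}$ consists of the functions with zero mean.

\subsection{Warped products}
Let $(Y,\omega_Y)$ be a compact Gauduchon manifold of complex dimension $k\geq 2$. Let $(Z,\omega_Z)$ be a compact Ricci-flat K\"ahler manifold of complex dimension $l\geq 1$, and put $m=k+l$. For a smooth positive function $w$ on $Y$ we set
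\[
\omega_w:=\omega_Y+w^{-1}\omega_Z\,.
\]
The equation we shall be concerned with is
\begin{equation}\label{eq:main}
\Delta_YF+VF+w\,\Delta_ZF=c-Kw^{\gamma}\mathrm{e}^F\qquad\text{on }Y\times Z\,,
\end{equation}
where $V$ is a divergence-free vector field on $Y$, $K$ is a smooth positive function on $Y$, and $c,\gamma$ are positive constants.

\begin{lem}\label{Lem:warp}
The Lee form of $\omega_w$ is $\theta_Y-l\,d\log w$. Moreover, setting $V=-\theta_Y^\sharp$, the following hold.
\begin{enumerate}
\item[(a)] Suppose that the mean $\bar s$ of $s^{\Ch}(\omega_Y)$ is positive. If $\omega_w$ is conformal to a metric of constant Chern scalar curvature, then \eqref{eq:main} has a solution with $c=2\bar s/m$ and $\gamma=l/m$.
\item[(b)] Suppose that the mean $\bar s$ of $s^{\Bis}(\omega_Y)$ is negative. If $\omega_w$ is conformal to a metric of constant Bismut scalar curvature, then \eqref{eq:main} has a solution with $c=-2\bar s/(m-2)$ and $\gamma=l/(m-2)$.
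\end{enumerate}
In both cases $K$ does not depend on $w$, and it depends smoothly on $\omega_Y$.
\end{lem}

\begin{proof}
The form $\omega_w^{m-1}$ is a linear combination of $w^{-l}\omega_Y^{k-1}\wedge\omega_Z^l$ and $w^{1-l}\omega_Y^k\wedge\omega_Z^{l-1}$. The second term is closed and has zero product with every $1$-form on $Y$. This gives the Lee form. By \eqref{eq:lap} and \eqref{eq:bis}, the Chern Laplacian of $\omega_w$ is given by $2\Delta^{\Ch}=\Delta_Y+V+w\Delta_Z$, and
\[
s^{\Ch}(\omega_w)=s^{\Ch}(\omega_Y)+l\Delta^{\Ch}\log w\,,\qquad s^{\Bis}(\omega_w)=s^{\Bis}(\omega_Y)-l\Delta^{\Ch}\log w\,.
\]

In case (a), write $s^{\Ch}(\omega_Y)=\bar s+\Delta^{\Ch}\eta$, where $\eta\in C^\infty(Y)$ has zero mean. Suppose $s^{\Ch}(\mathrm{e}^f\omega_w)=\lambda$. By \eqref{eq:conf}, the function $F=f-(\eta+l\log w)/m$ satisfies
\[
m\Delta^{\Ch}F=\bar s-\lambda\,\mathrm{e}^{\eta/m}w^{l/m}\mathrm{e}^F\,.
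\]
Integration against the volume form of $\omega_Y+\omega_Z$ shows that $\lambda>0$. Adding a constant to $F$, we obtain \eqref{eq:main} with $K=\mathrm{e}^{\eta/m}$.

In case (b), write $s^{\Bis}(\omega_Y)=\bar s+\Delta^{\Ch}\eta$ and suppose $s^{\Bis}(\mathrm{e}^f\omega_w)=\lambda$. Then $F=f+(\eta-l\log w)/(m-2)$ satisfies
\[
(m-2)\Delta^{\Ch}F=-\bar s+\lambda\,\mathrm{e}^{-\eta/(m-2)}w^{l/(m-2)}\mathrm{e}^F\,.
\]
Now $\lambda<0$, and we conclude in the same way.
\end{proof}

\subsection{Symmetry of solutions}

\begin{lem}\label{Lem:sym}
Let $(X,\omega)$ be a compact Hermitian manifold with Lee form $\theta=du+\xi^\flat$, where the flow of $\xi$ consists of holomorphic isometries preserving the function $u$. If $\mathrm{e}^f\omega$ has constant Chern scalar curvature, then $\xi f=0$.
\end{lem}

\begin{proof}
By \eqref{eq:lap} and \eqref{eq:conf}, for some constant $\lambda$ we have
\[
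s^{\Ch}(\omega)-\tfrac m2\,\mathrm{e}^u\dv(\mathrm{e}^{-u}\nabla f)+\tfrac m2\,\xi f=\lambda\mathrm{e}^f\,.
\]
Multiply by $\xi f$ and integrate against the $\xi$-invariant measure $\mathrm{e}^{-u}\omega^m$. The first term, the second term and the right-hand side give the integrals of
\[
\xi\bigl(s^{\Ch}(\omega)f\bigr)\,,\qquad \tfrac m4\,\xi|\nabla f|^2\,,\qquad \lambda\,\xi(\mathrm{e}^f)\,,
\]
respectively. All of these vanish. Hence the integral of $(\xi f)^2$ is zero.
\end{proof}

\section{A non-existence theorem for Liouville equations}\label{Sec:Liou}

This section is purely Riemannian, and is devoted to the following result.

\begin{thm}\label{Thm:Liou}
Let $(Y,g_Y)$ be a closed Riemannian manifold of real dimension $p\geq 3$, with a divergence-free vector field $V$ and a smooth positive function $K$. Let $Z$ be a closed Riemannian manifold, possibly a point, and let $\gamma>2/p$. Then there is $c_0>0$ such that, for every $c\in(0,c_0]$, there is a smooth function $w\geq 1$ on $Y$ for which \eqref{eq:main} has no smooth solution.

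The constant $c_0$ can be chosen uniformly when $(g_Y,V,K)$ varies in a smooth family over a compact interval.
\end{thm}

\subsection{The weight}
Let $N=Y\times Z$ with the product metric and let $\nu=\dim_\R N\geq 3$. Unless otherwise stated, integrals are taken over $N$. Fix $\beta\in(2/\gamma,p)$ and $o\in Y$. Let $\rho$ be the distance from $o$ in $Y$, regarded also as a function on $N$.

The vector field $\Xi=\rho\nabla\rho$ on $Y$ satisfies $\nabla\Xi=\mathrm{Id}+O(\rho^2)$. As $p\geq 3$ and $\beta<p$, we may fix $R\in(0,1)$ such that on $\{\rho\leq 4R\}$ the field $\Xi$ is smooth and
\begin{equation}\label{eq:R}
\tfrac12(\dv\Xi)|v|^2-\langle\nabla_v\Xi,v\rangle+\langle\Xi,v\rangle\langle V,v\rangle\geq\tfrac14|v|^2\,,\qquad \dv\Xi\geq\tfrac12(p+\beta)\,,
\end{equation}
for all $v\in TY$. Take a smooth $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,R/2]$ and to $0$ on $[R,\infty)$. For $0<\delta<R$ we define
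\[
w=w_\delta:=\exp\left(\beta\int_\rho^\infty\frac{t\,\chi(t)}{t^2+\delta^2}\,dt\right).
\]
This is a smooth function with $w\geq 1$, and $w=1$ on $\{\rho\geq R\}$. On $\{\rho\leq R\}$ it satisfies
\begin{equation}\label{eq:w}
-\beta w\leq\Xi w\leq 0\,,\qquad C^{-1}(\rho+\delta)^{-\beta}\leq w\leq C(\rho+\delta)^{-\beta}\,.
\end{equation}

Throughout the section, constants do not depend on $\delta$, on $c$, or on the solution. They depend only on $Z,\gamma,\beta$ and on bounds for $(g_Y,V,K)$, which accounts for the last assertion of Theorem \ref{Thm:Liou}. We always assume that $c$ is small.

Suppose that $F$ solves \eqref{eq:main}. We set
\begin{gather*}
L=\Delta_Y+V+w\Delta_Z\,,\qquad u=F-\min F\geq 0\,,\qquad\kappa=\mathrm{e}^{\min F}\,,\\
\sigma=\kappa Kw^\gamma\mathrm{e}^u\,,\qquad \mu=\int\sigma\,,\qquad E=\int\bigl(|\nabla_Yu|^2+w|\nabla_Zu|^2\bigr)\,.
\end{gather*}
Thus $Lu=c-\sigma$, and the mass $\mu=c\,\mathrm{Vol}(N)$ is small. Since $\kappa\int K\leq\mu$, we may assume $\kappa K\leq 1$.

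The heat semigroup of $L$ preserves the Riemannian measure of $N$, and $-\int\phi L\phi\geq\int|\nabla\phi|^2$ for all $\phi$. By the Nash and Poincar\'e inequalities, its kernel differs from $\mathrm{Vol}(N)^{-1}$ by at most $C\mathrm{e}^{-t/C}$ for $t\geq 1$. The kernel is also non-negative, so the Green function of $-L$ with zero mean is bounded below by $-C$. Therefore $\min F$ differs from the mean of $F$ by at most $C\mu$. Together with $E=\int u(\sigma-c)$, this gives
\begin{equation}\label{eq:L1}
\int u\leq C\mu\,,\qquad\int u\sigma\leq E+C\mu^2\,.
\end{equation}

\subsection{A monotonicity formula}
On $\{\rho>R\}$ we have
\begin{equation}\label{eq:out}
\Delta u+Vu=c-\sigma\,,\qquad\nabla\sigma=\sigma(\nabla u+\nabla\log K)\,.
\end{equation}
Let $r_0\leq R/4$ be a small radius, below the injectivity radius of $N$. Denote by $a$ the area of the unit sphere of $\R^\nu$. For $x\in N$ with $\rho(x)\geq 3R/2$ and for $r\leq r_0$, we define
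\[
\cD(x,r)=r^{2-\nu}\!\int_{B_r(x)}\!\sigma\,,\qquad
\cE(x,r)=r^{2-\nu}\!\int_{B_r(x)}\!|\nabla u|^2\,,\qquad
\cH(x,r)=r^{1-\nu}\!\int_{\partial B_r(x)}\!u\,.
\]
All three quantities are non-negative.

\begin{lem}\label{Lem:mono}
If $r_0$ is small enough, there are constants $A,C$ such that $\cM:=\mathrm{e}^{Ar}\bigl(\frac12\cE-\cD+2\cH\bigr)$ satisfies
\[
\cM(x,r)\leq\cM(x,s)+\int_r^s\min\{4a,\,5\cD(x,t)\}\frac{dt}{t}+C\,,\qquad 0<r\leq s\leq r_0\,.
\]
\end{lem}

\begin{proof}
Let $r$ also denote the distance from $x$, and let $\xi=r\nabla r$. By \eqref{eq:out},
\[
\dv\Bigl[\bigl(\tfrac12|\nabla u|^2-\sigma\bigr)\xi-(\xi u)\nabla u\Bigr]=(\nu-2)\bigl(\tfrac12|\nabla u|^2-\sigma\bigr)-2\sigma+O(r)\bigl(|\nabla u|^2+\sigma+1\bigr)\,.
\]
Integrating over $B_r(x)$ gives
\[
r\,\partial_r\bigl(\tfrac12\cE-\cD\bigr)=r^{3-\nu}\int_{\partial B_r}(\partial_ru)^2-2\cD+O(r)(\cE+\cD+1)\,.
\]
Put $b=-r^{2-\nu}\int_{\partial B_r}\partial_ru$. From \eqref{eq:out} and $u\geq 0$ we get
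\[
b=\cD+O(r)\bigl(\sqrt{\cE}+1\bigr)\,,\qquad r\,\partial_r\cH=-b+O(r)\cH\,.
\]
The Cauchy-Schwarz inequality gives $r^{3-\nu}\int_{\partial B_r}(\partial_ru)^2\geq(1-Cr)b^2/a$. Hence $\cM_0=\frac12\cE-\cD+2\cH$ satisfies
\[
r\,\partial_r\cM_0\geq\frac{\cD^2}{a}-4\cD-C_1r\bigl(\cE+\cH+\cD^2+1\bigr)\,.
\]
Since $\cE+\cH\leq 2(\cM_0+\cD)$, the choice $A=2C_1$ yields
\[
r\,\partial_r\cM\geq\mathrm{e}^{Ar}\Bigl(\bigl(a^{-1}-Cr\bigr)\cD^2-4\cD-Cr\Bigr)\,.
\]
For small $r_0$ the right-hand side is at least $-5\cD-Cr$. Minimising in $\cD$, we see that it is also at least $-4a-Cr$. Integration concludes the proof.
\end{proof}

We now fix $r_0$. By \eqref{eq:L1} and the trace inequality,
\begin{equation}\label{eq:start}
\cM(x,s)\leq C(E+1)\qquad\text{for }r_0/2\leq s\leq r_0\,.
\end{equation}
Hence Lemma \ref{Lem:mono} gives
\begin{equation}\label{eq:EH}
\cE(x,r)+\cH(x,r)\leq C\Bigl(E+1+\log\frac{r_0}{r}+\cD(x,r)\Bigr)\,.
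\end{equation}

The next lemma says that near a point of concentration $\cM$ must grow at the maximal rate $4a$ allowed by Lemma \ref{Lem:mono}.

\begin{lem}\label{Lem:conc}
There is a constant $C_*$ with the following property. Let $\rho(x)\geq 2R$ and $r\leq r_0$. If $\cM(y,r)<4a\log(1/r)-C_*$ for all $y\in B_r(x)$, then $\sigma\leq 16r^{-2}$ on $B_{r/2}(x)$.
\end{lem}

\begin{proof}
Let $y$ maximise $(r-\mathrm{dist}(x,y))^2\sigma(y)$ over $B_r(x)$. If the maximum is at most $4$, we are done. Otherwise put $s=\sigma(y)^{-1/2}$. Then $s<\frac12(r-\mathrm{dist}(x,y))$, and so $\sigma\leq 4s^{-2}$ on $B_s(y)$.

On this ball the function $u(y)+C-u$ is therefore non-negative. It equals $C$ at $y$, and its image under $\Delta+V$ is bounded by $Cs^{-2}$ in absolute value. By the Harnack inequality \cite[Theorems 8.17 and 8.18]{GT}, $u\geq u(y)-C$ on $\overline{B_{s/2}(y)}$. As $\kappa K\leq 1$, we have $u(y)\geq 2\log(1/s)$. Thus
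\[
\cH(y,s/2)\geq 2a\log(1/s)-C\,,\qquad\cD(y,s/2)\leq C\,,
\]
and so $\cM(y,s/2)\geq 4a\log(1/s)-C$. Lemma \ref{Lem:mono} now gives $\cM(y,r)\geq 4a\log(1/r)-C$. This contradicts the hypothesis if $C_*$ is large.
\end{proof}

\subsection{The energy estimate}

\begin{prop}\label{Prop:energy}
There is $c_0>0$ such that, if $c\leq c_0$, every solution of \eqref{eq:main} with $w=w_\delta$ satisfies $E\leq C\mu$.
\end{prop}

\begin{proof}
\emph{Step 1.} We first show that
\begin{equation}\label{eq:step1}
\int_{\{\rho\geq 2R\}}u\sigma\leq C\mu(E+1)\,.
\end{equation}
Set $\eta=2^{2-\nu}a/5$ and $r_*=r_0\mathrm{e}^{-\Lambda(E+1)}$, where the constant $\Lambda\geq 1$ will be fixed in a moment. Call a point $x$ with $\rho(x)\geq 2R$ \emph{good} if $\cD(x,r)<\eta$ for all $r\in[r_*,r_0]$, and \emph{bad} otherwise.

Let $x$ be good and let $y\in B_{r_*}(x)$. For $t\in[r_*,r_0/2]$ we have $B_t(y)\subset B_{2t}(x)$, so $5\cD(y,t)\leq a$. By Lemma \ref{Lem:mono} and \eqref{eq:start},
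\[
\cM(y,r_*)\leq(C+a\Lambda)(E+1)\,,
\]
with $C$ independent of $\Lambda$. On the other hand, $4a\log(1/r_*)\geq 4a\Lambda(E+1)$. We fix $\Lambda$ so large that Lemma \ref{Lem:conc} applies at radius $r_*$. Then $\sigma\leq 16r_*^{-2}$ on $B_{r_*/2}(x)$. The Harnack inequality for $u\geq 0$, together with \eqref{eq:EH}, gives
\[
u(x)\leq C\bigl(\cH(x,r_*/4)+1\bigr)\leq C(E+1)\,.
\]
So the good points contribute at most $C\mu(E+1)$ to the integral in \eqref{eq:step1}.

For a bad point $x$, let $r_x$ be the largest radius in $[r_*,r_0]$ with $\cD(x,r_x)\geq\eta$. Then $r_x^{\nu-2}\leq\mu/\eta$, so $10r_x\leq r_0$ if $c_0$ is small. By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)$, with $r_i=r_{x_i}$, such that the balls $B_{5r_i}(x_i)$ cover the bad set. Disjointness gives
\begin{equation}\label{eq:content}
\sum_ir_i^{\nu-2}\leq\mu/\eta\,.
\end{equation}
We have $\cD(x_i,10r_i)<\eta$ and $r_i\geq r_*$. Hence, by \eqref{eq:EH},
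\[
\cE(x_i,10r_i)+\cH(x_i,10r_i)\leq C(E+1)\,.
\]
Let $u_i$ be the mean of $u$ on $\partial B_{10r_i}(x_i)$, so that $u_i\leq C(E+1)$. Let $\zeta$ be a standard cut-off function for $B_{5r_i}(x_i)\subset B_{10r_i}(x_i)$. We integrate by parts and use the Poincar\'e inequality to obtain
\begin{align*}
\int\zeta^2u\sigma&=u_i\int\zeta^2\sigma+\int\zeta^2(u-u_i)(c-\Delta u-Vu)\\
&\leq Cr_i^{\nu-2}\bigl(u_i+\cE(x_i,10r_i)+1\bigr)\leq Cr_i^{\nu-2}(E+1)\,.
\end{align*}
Summing over $i$ and using \eqref{eq:content} proves \eqref{eq:step1}.

\smallskip
\emph{Step 2.} Let now $\zeta$ be a cut-off function equal to $1$ on $\{\rho\geq 3R\}$ and to $0$ on $\{\rho\leq 2R\}$. Testing \eqref{eq:out} with $\zeta^2u$ gives
\[
\int\zeta^2|\nabla u|^2\leq 2\int\zeta^2u\sigma+C\int u^2\,.
\]
By \eqref{eq:L1} and interpolation, $\int u^2\leq\epsilon E+C_\epsilon\mu^2$ for every $\epsilon>0$. Therefore
\begin{equation}\label{eq:step2}
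\int_{\{\rho\geq 3R\}}|\nabla u|^2\leq C\mu(E+1)+C\epsilon E+C_\epsilon\mu^2\,.
\end{equation}

\smallskip
\emph{Step 3.} It remains to estimate the energy near the peak. Let $W$ be the product of $\Xi$ with a cut-off function of $\rho$ which equals $1$ on $\{\rho\leq 3R\}$ and vanishes on $\{\rho\geq 4R\}$. Multiplying $Lu=c-\sigma$ by $Wu$ and integrating by parts, we find
\begin{multline*}
\int\Bigl(\tfrac12(\dv W)|\nabla_Yu|^2-\langle\nabla_{\nabla_Yu}W,\nabla_Yu\rangle+(Wu)(Vu)+\tfrac12\dv(wW)|\nabla_Zu|^2\Bigr)\\
=-c\int u\dv W+\int\sigma\bigl(\dv W+W\log K+\gamma W\log w\bigr)\,.
\end{multline*}
The right-hand side is at most $C\mu$, by \eqref{eq:w} and \eqref{eq:L1}. On $\{\rho\leq 3R\}$, by \eqref{eq:R} and \eqref{eq:w}, the integrand on the left is at least
\[
\tfrac14|\nabla_Yu|^2+\tfrac14(p-\beta)w|\nabla_Zu|^2\,.
\]
Elsewhere it is at least $-C|\nabla u|^2$. Hence $E\leq C\mu+C\int_{\{\rho\geq 3R\}}|\nabla u|^2$, and \eqref{eq:step2} yields
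\[
E\leq C\mu+C(\mu+\epsilon)E+C_\epsilon\mu^2\,.
\]
We conclude by choosing first $\epsilon$ and then $c_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Liou}]
Fix $c\in(0,c_0]$, so that $\mu>0$ is fixed too. Suppose that \eqref{eq:main} has a solution with $w=w_\delta$ for arbitrarily small $\delta$. For $0<s<R$, let $\phi_s$ be a cut-off function on $Y$ equal to $1$ on $\{\rho\leq s\}$, supported in $\{\rho\leq 2s\}$, and with $|\nabla\phi_s|\leq C/s$.

Test the equation with $\phi_\delta^2\mathrm{e}^{-u}$. Since $u\geq 0$, Young's inequality gives
\begin{align*}
\kappa\int Kw^\gamma\phi_\delta^2&\leq\int\mathrm{e}^{-u}\Bigl(c\,\phi_\delta^2+2\phi_\delta\langle\nabla\phi_\delta,\nabla_Yu\rangle-\phi_\delta^2|\nabla_Yu|^2-\phi_\delta^2\,Vu\Bigr)\\
&\leq C\int\bigl(\phi_\delta^2+|\nabla\phi_\delta|^2\bigr)\,.
\end{align*}
By \eqref{eq:w} we infer $\kappa\leq C\delta^{\beta\gamma-2}$. As $\beta\gamma>2$, it follows that $\kappa\to 0$ when $\delta\to 0$.

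Proposition \ref{Prop:energy} and \eqref{eq:L1} give $\int u\sigma\leq C_2\mu$. So the set $\{u\leq 4C_2\}$ carries at least three quarters of the mass of $\sigma$. Fix $s$. On $\{u\leq 4C_2\}\cap\{\rho\geq s\}$ we have $\sigma\leq C\kappa s^{-\beta\gamma}$, which tends to zero with $\delta$. Therefore, for small $\delta$, the set $\{\rho<s\}$ carries at least half of the mass. Testing the equation with $\phi_s$, we conclude that
\[
\frac\mu2\leq\int\phi_s\sigma=\int\bigl(c\,\phi_s+\langle\nabla\phi_s,\nabla_Yu\rangle-\phi_s\,Vu\bigr)\leq Cs^p+C\sqrt\mu\,s^{(p-2)/2}\,.
\]
Since $p\geq 3$, this is false for small $s$.
\end{proof}

\section{Proof of Theorems \ref{Thm:A} and \ref{Thm:B}}\label{Sec:AB}

\begin{proof}[Proof of Theorem \ref{Thm:A}]
By a lemma of Lamari \cite[Lemme 3.3]{Lam}, a real Bott-Chern class of bidegree $(1,1)$ on $Y$ is pseudoeffective if and only if it pairs non-negatively with $\omega^{k-1}$ for every Gauduchon metric $\omega$. Moreover, $\int_Ys^{\Ch}(\omega)\,\omega^k$ is a fixed positive multiple of the pairing of $c_1^{\mathrm{BC}}(Y)$ with $\omega^{k-1}$. The hypothesis thus provides Gauduchon metrics $\omega_-$ and $\omega_+$ of negative and positive total Chern scalar curvature.

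Every positive $(k-1,k-1)$-form has a unique positive $(k-1)$-th root \cite{Mich}. So the formula
\[
\omega_t^{k-1}=(1-t)\omega_-^{k-1}+t\omega_+^{k-1}\,,\qquad t\in[0,1]\,,
\]
defines a smooth family of Gauduchon metrics. The mean of $s^{\Ch}(\omega_t)$ is continuous in $t$ and changes sign, so it takes arbitrarily small positive values.

We apply Lemma \ref{Lem:warp} (a) with $\omega_Y=\omega_t$. Here $p=2k$ and $\gamma=l/(k+l)$. The inequality $\gamma>2/p$ is equivalent to $(k-1)(l-1)>1$, which holds by assumption. Let $c_0$ be given by Theorem \ref{Thm:Liou} for this family, and choose $t$ with $0<c\leq c_0$. We obtain a function $w$ such that $\omega_w$ is not conformal to any metric of constant Chern scalar curvature.

If $Y=\mathbb{P}^1\times\Sigma$, we may take for $\omega_\pm$ products of metrics of constant curvature. Then $\omega_t$ is K\"ahler, the Lee form of $\omega_w$ is $-l\,d\log w$, and $w^{l/(m-1)}\omega_w$ is balanced.
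\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
Let $\omega_j$ be the Ricci-flat K\"ahler metric of $X_j$ and let $k_j=\dim_\C X_j$. Put $Y=X_1\times X_2$ and $Z=X_3$, and write $d=d_1+d_2$ on $Y$. Choose $v\in C^\infty(Y)$ with $d_1d_2v\not\equiv 0$.

The Lee form of $\mathrm{e}^{tv}\omega_1+\omega_2$ is $t(k_1dv-d_1v)$, which is not closed for $t\neq 0$. Let $\omega_t$, for $t\in[0,1]$, be the Gauduchon metric of unit volume in its conformal class. The conformal factor is determined by the one-dimensional kernel of an elliptic operator, so $\omega_t$ depends smoothly on $t$. Its Lee form $\theta_t$ vanishes if and only if $t=0$.

Since $c_1^{\mathrm{BC}}(Y)=0$, the total Chern scalar curvature of $\omega_t$ is zero. By \eqref{eq:bis}, the mean of $s^{\Bis}(\omega_t)$ is $-\int_Y|\theta_t|^2$. It is negative for $t>0$ and tends to zero with $t$.

We apply Lemma \ref{Lem:warp} (b). Now $p=2k\geq 4$ and $\gamma=l/(k+l-2)$. The inequality $\gamma>2/p$ is equivalent to $(k-1)(l-1)>-1$, so it holds. For small $t>0$, Theorem \ref{Thm:Liou} provides $w$ such that $\omega_t+w^{-1}\omega_3$ is not conformal to any metric of constant Bismut scalar curvature.

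This metric is a combination of the three given metrics with positive functions as coefficients. Hence it is hyperhermitian when they are hyperk\"ahler.
\end{proof}

\section{Proof of Theorem \ref{Thm:C}}\label{Sec:C}

Let $(T,g_T)$ be a flat hyperk\"ahler torus of quaternionic dimension $n-1\geq 1$, and let $b\in T$ generate a dense subgroup. We consider the compact hypercomplex manifold
\[
M=\bigl((\H\setminus\{0\})\times T\bigr)/\mathbb{Z}\,,\qquad (q,y)\sim(\mathrm{e}\,q,\,y+b)\,.
\]
Write $\H\setminus\{0\}=\R\times S^3$ with $t=\log|q|$. For a smooth positive function $w$ on $S^3$, the metric
\[
g_w=|q|^{-2}|dq|^2+w^{-1}g_T=dt^2+g_{S^3}+w^{-1}g_T
\]
is hyperhermitian and descends to $M$. By \eqref{eq:lap}, the metric $|q|^{-2}|dq|^2$ has
\[
\theta=-2dt\,,\qquad 2\Delta^{\Ch}=\partial_t^2+2\partial_t+\Delta_{S^3}\,,\qquad s^{\Ch}=\Delta^{\Ch}(4t)=4\,.
\]
The curvature computations in Lemma \ref{Lem:warp} are local, so they apply to $g_w$ with $m=2n$ and $l=2n-2$. In particular, the Lee form of $g_w$ is $-2dt-(2n-2)\,d\log w$. The flow of $\partial_t$ consists of holomorphic isometries preserving $w$.

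Suppose that $\mathrm{e}^fg_w$ has constant Chern scalar curvature $\lambda$. By Lemma \ref{Lem:sym} we have $\partial_tf=0$. The lift of $f$ to $(\H\setminus\{0\})\times T$ is then invariant under the translation by $b$, hence under all of $T$. So $f$ is a function on $S^3$, and $F=f-\frac{n-1}{n}\log w$ satisfies
\[
n\Delta_{S^3}F=4-\lambda\,w^{(n-1)/n}\mathrm{e}^F\,.
\]
Integration shows that $\lambda>0$. After adding a constant to $F$ we obtain
\begin{equation}\label{eq:S3}
\Delta_{S^3}F=\frac4n-w^{(n-1)/n}\mathrm{e}^F\,.
\end{equation}

Now apply Theorem \ref{Thm:Liou} with $Y=S^3$, $V=0$, $K=1$, $\gamma=1$ and $Z$ a point. The resulting constant $c_0$ does not depend on $n$. If $n\geq 4/c_0$, we can choose $w^{(n-1)/n}$ so that \eqref{eq:S3} has no solution. \qed

\section{Proof of Theorem \ref{Thm:D}}\label{Sec:D}

\subsection{Reduction to one variable}
Let $\psi$ be admissible. Where $z_1z_2\neq 0$, we use the local holomorphic coordinates
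\[
\zeta=\frac{\log z_1}{a_1}-\frac{\log z_2}{a_2}\,,\qquad\upsilon=\frac{\log z_2}{a_2}\,,
\]
and we put $x=\zeta+\bar\zeta$. A function invariant under $\xi$ and $\mathbb{T}^2$ depends only on $x$. If it is smooth on $\C^2\setminus\{0\}$, its derivative in $x$ tends to zero as $x\to\pm\infty$. We have $\psi=\upsilon+\bar\upsilon+h(x)$ and
\[
\omega_\psi=h''\sqrt{-1}\,d\zeta\wedge d\bar\zeta+\sqrt{-1}\,(d\upsilon+h'd\zeta)\wedge\overline{(d\upsilon+h'd\zeta)}\,.
\]
Setting $k=(\log h'')'$, we obtain
\begin{equation}\label{eq:1d}
s^{\Ch}(\omega_\psi)=-k'/h''\,,\qquad\Delta^{\Ch}f=f''/h''\quad\text{for }f=f(x)\,.
\end{equation}

A first admissible function $\psi_0$ goes back to Gauduchon and Ornea \cite{GO}. It is defined by
\[
|z_1|^2\mathrm{e}^{-a_1\psi_0}+|z_2|^2\mathrm{e}^{-a_2\psi_0}=1\,.
\]
Put $y=|z_1|^2\mathrm{e}^{-a_1\psi_0}\in[0,1]$ and $P=a_1y+a_2(1-y)$. Then
\begin{gather*}
x=\frac{\log y}{a_1}-\frac{\log(1-y)}{a_2}\,,\qquad\frac{dy}{dx}=\frac{a_1a_2\,y(1-y)}{P}\,,\\
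h_0'=\frac{a_1y}{P}\,,\qquad h_0''=\frac{a_1^2a_2^2\,y(1-y)}{P^3}\,.
\end{gather*}
For any admissible $\psi$, the ratio $h''/h_0''=\omega_\psi^2/\omega_{\psi_0}^2$ is a smooth positive invariant function. Hence
\begin{equation}\label{eq:asym}
h''\leq C\mathrm{e}^{-a_2|x|}\,,\qquad k(-\infty)=a_1\,,\qquad k(+\infty)=-a_2\,.
\end{equation}

\begin{es}
We construct an admissible function with positive Chern scalar curvature. Let
\[
h'=\frac{2a_2y+(a_1-a_2)y^2}{a_1+a_2}\,,\qquad\text{so that}\qquad h''=\frac{2a_1a_2}{a_1+a_2}\,y(1-y)\,.
\]
The difference $h'-h_0'$ is smooth in $y$ and vanishes at $y=0$ and $y=1$. So $h-h_0$ is a smooth function of $y\in[0,1]$, and $\psi=\psi_0+h-h_0$ is smooth. The ratio $h''/h_0''$ is positive on $[0,1]$, so $\psi$ is admissible. Finally, $k=a_1a_2(1-2y)/P$ and
\[
s^{\Ch}(\omega_\psi)=\frac{a_1a_2(a_1+a_2)^2}{2P^3}>0\,.
\]
This proves the first assertion of Theorem \ref{Thm:D}.
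\end{es}

The Lee form of $\omega_\psi+\omega_T$ is $-d\psi$. Since $\iota_{\xi^{1,0}}\omega_\psi=\frac{\sqrt{-1}}{2}\bar\partial\psi$, its dual vector field is a non-zero constant multiple of $\xi$. The flow of $\xi$ consists of holomorphic isometries.

Suppose that $\mathrm{e}^f(\omega_\psi+\omega_T)$ has constant Chern scalar curvature $\lambda$. Lemma \ref{Lem:sym} gives $\xi f=0$. By \eqref{eq:Hopf}, the lift of $f$ is invariant under $\tau$, hence under $\mathbb{T}^2\times T$. Thus $f=f(x)$, and by \eqref{eq:conf} and \eqref{eq:1d} the equation reads
\begin{equation}\label{eq:ode}
-(k+mf')'=\lambda h''\mathrm{e}^f\,.
\end{equation}

\subsection{The obstruction}
Assume $s^{\Ch}(\omega_\psi)>0$. Then $k$ is strictly decreasing, so $k>-a_2$. Let $f$ be a solution, and put $v=k+mf'$ and $Q=\lambda h''\mathrm{e}^f=-v'$. By \eqref{eq:asym}, $v$ has limits $a_1$ at $-\infty$ and $-a_2$ at $+\infty$. Hence
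\[
\int_\R Q=a_1+a_2\,,\qquad\int_\R Qv=\frac{a_1^2-a_2^2}{2}\,.
\]
In particular $Q>0$. Since $mQ'=\bigl((m-1)k+v\bigr)Q$ and $Q$ vanishes at infinity, we get
\[
0=(m-1)\int_\R Qk+\int_\R Qv>(a_1+a_2)\Bigl(-(m-1)a_2+\frac{a_1-a_2}{2}\Bigr)\,.
\]
That is, $a_1<(2m-1)a_2$.

\subsection{Existence}
Conversely, assume $a_1<(2m-1)a_2$, and choose $\alpha$ with $(a_1+a_2)/(2m)<\alpha<a_2$. On functions with $f'\in L^2(\R)$ consider
\[
\mathcal{J}(f)=\frac m2\int_\R(f')^2-\int_\R k'f-(a_1+a_2)\log\int_\R h''\mathrm{e}^f\,.
\]
This functional is unchanged by adding constants, so we normalise $f(0)=0$. Writing $D=\int_\R(f')^2$, we have
\[
|f(x)|\leq\sqrt{D|x|}\leq\alpha|x|+\frac{D}{4\alpha}\,.
\]
Both $h''$ and $k'=-s^{\Ch}(\omega_\psi)h''$ are $O(\mathrm{e}^{-a_2|x|})$. Therefore
\[
\mathcal{J}(f)\geq\Bigl(\frac m2-\frac{a_1+a_2}{4\alpha}\Bigr)D-C\sqrt D-C\,,
\]
and the coefficient of $D$ is positive. By dominated convergence, the last two terms of $\mathcal{J}$ are continuous along weakly convergent sequences. So $\mathcal{J}$ has a minimiser $f$, which solves \eqref{eq:ode} for some $\lambda>0$.

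By \eqref{eq:ode}, $f''$ decays exponentially. As $f'\in L^2(\R)$, so does $f'$, and $f$ is bounded. We have thus found a bounded solution of the Chern-Yamabe equation on the complement of the complex hypersurface $\{z_1z_2=0\}\subset X$. This hypersurface has zero capacity, so $f$ is a weak solution on $X$. By elliptic regularity it is smooth. \qed

\end{document}
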